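\documentclass[12pt, a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,a4wide}

\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cD}{\overline{\mathbb{D}}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\db}{\bar\partial}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand\Re{\operatorname{Re}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\begin{document}
\title{\textbf{Beurling--Carleson disks and cyclic vectors in several complex variables}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The theorem of Korenblum and Roberts describes the bounded functions which are cyclic in the Bergman space of the unit disk. We solve the corresponding problem in the ball, the polydisk and every other bounded convex domain in $\C^n$, and in bounded pseudoconvex domains with $C^2$ boundary. A bounded function is cyclic if and only if it is outer along every analytic disk on whose boundary the distance to the complement of the domain has an integrable logarithm. The same disks decide when one bounded function lies in the invariant subspace generated by another, and both results extend to functions of moderate growth. In the Hardy spaces $H^p$ of the ball with $p<2$, we prove that a bounded function is cyclic if and only if it is outer with respect to every Jensen measure with density in $L\log L$.
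\end{abstract}

\section{Introduction}

Let $\Omega$ be a bounded convex domain in $\C^n$, for instance the unit ball $\B$ or the polydisk $\D^n$, and let $A^2$ be the Bergman space of square-integrable holomorphic functions in $\Omega$. A function $f$ is \textit{cyclic} if the closure $[f]$ of its polynomial multiples is the whole space. Which bounded functions are cyclic? More generally, given two bounded functions $f$ and $g$, when does $g$ belong to $[f]$?

In the unit disk $\D$ the answers are classical. Let $dm$ be the normalized Lebesgue measure on the circle $\T$. A closed set $E\subset\T$ is a \textit{Beurling--Carleson set of measure zero} if
\begin{equation}\label{BCset}
\int_\T\log\frac{1}{\dist(\zeta,E)}\,dm(\zeta)<\infty.
\end{equation}
A bounded function without zeros is cyclic if and only if the singular measure of its inner factor vanishes on all such sets. The necessity goes back to Shapiro \cite{shapiro}, and the sufficiency was proved independently by Korenblum \cite{kor2} and Roberts \cite{roberts}. Functions of moderate growth, and the subspaces which they generate, are treated in \cite{kor1} and \cite{brownkor}.

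In several variables there is no inner-outer factorization from which to start. Rudin \cite[Section 4.4]{rudinpoly} showed that the obvious notion of an outer function does not characterize cyclicity in the Hardy space of the bidisk. Doubtsov \cite{doubtsov} constructed inner functions in the ball which are weakly outer, a property of the same kind as cyclicity in a Bergman space. Much is known about sufficient conditions and about special classes, such as polynomials and smooth functions, and we refer to \cite{abnik}, \cite{nik} and \cite{vav} for recent accounts. To our knowledge, no necessary and sufficient condition for cyclicity of a general bounded function has been available in the Bergman or Hardy spaces of the ball or the polydisk when $n\geq2$.

Our approach starts from an idea of Limani and Malman \cite{LM}. They attach to a Beurling--Carleson set an outer \textit{cut-off function}, whose decay absorbs any polynomial growth near the set. With its help they produce smooth Cauchy transforms, that is, continuous functionals on Bergman-type spaces, which force a given inner factor to survive a passage to the limit. They call this conclusion a \textit{permanence principle}. Outer functions with prescribed modulus are not available in $\Omega$, but they are available on each analytic disk $\vp:\D\to\Omega$. We shall see that a cut-off function which absorbs polynomial growth along $\vp$ exists as soon as
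\begin{equation}\label{BCdisk}
\int_\T\log\frac{1}{\dist(\vp(\zeta),\partial\Omega)}\,dm(\zeta)<\infty.
\end{equation}
In view of \eqref{BCset}, we call such a map a \textit{Beurling--Carleson disk}. Sections \ref{cutoffsec} and \ref{permsec} show that each of these disks carries a permanence principle, so that an inner factor of $f\circ\vp$ prevents $f$ from being cyclic.

Our main result, Theorem \ref{main}, is that there are no other obstructions. \textit{A bounded function $f$ is cyclic if and only if $f\circ\vp$ is outer for every Beurling--Carleson disk $\vp$. A bounded function $g$ belongs to $[f]$ if and only if $g/f$ is holomorphic and of Smirnov class along every such disk.} The theorem also covers weighted spaces, pseudoconvex domains, and unbounded functions of moderate growth. The main work is done in Section \ref{disksec}, where a Beurling--Carleson disk is constructed whenever a certain weight cannot be approximated from below by bounded plurisubharmonic functions. Approximation of this type has been studied by Nilsson and Wikstr\"om \cite{NW}, and our construction rests on the disk method of Poletsky \cite{poletsky} and of Bu and Schachermayer \cite{BS}. The disks in Poletsky's formula are relatively compact, so a zero-free function is always outer along them. We therefore need an infinite iteration, with control of the boundary values of its limit. In Section \ref{bergsec} an $L^2$-estimate for the $\db$-equation completes the proof.

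Section \ref{testsec} shows how the criterion is checked in practice. For $n=1$ it gives a short proof of the theorem of Korenblum and Roberts. In all dimensions it gives a test in terms of the decay of $|f|$, and another in terms of divisibility. We also exhibit a non-cyclic function in the ball which is outer on every complex line, so curved disks cannot be dispensed with.

In the final Section \ref{hardysec} we turn to the Hardy spaces of the ball. There the role of \eqref{BCdisk} is taken over by Jensen measures on the sphere whose densities lie in $L\log L$, and Theorem \ref{hardy} describes in these terms the bounded cyclic vectors of $H^p$ for all $p<2$.

Two questions are not settled here. For $p\geq2$ we prove only the necessity of the Hardy space condition, and the Hardy spaces of the polydisk are not treated. Also, an arbitrary unbounded function in $A^2$ falls under Theorem \ref{main} only when it is regarded as an element of a larger weighted Bergman space.

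\section{Cut-off functions along analytic disks}\label{cutoffsec}

\subsection{Domains and spaces}

From now on, $\Omega\subset\C^n$ is a bounded domain which is either convex, or pseudoconvex with $C^2$ boundary. We abbreviate plurisubharmonic to psh. Fix a locally Lipschitz function $\delta:\Omega\to(0,1)$ such that
\[
-\delta\ \text{ is psh},\qquad \delta(z)\asymp\dist(z,\partial\Omega)^\kappa\quad\text{for some }0<\kappa\leq1.
\]
In a convex domain we always take a constant multiple of the distance to the boundary, which is concave. In the other case $\delta$ is provided by the theorem of Diederich and Forn\ae ss \cite{DF}. The function
\[
\rho:=\log(1/\delta)
\]
is positive, continuous and psh, and its sublevel sets $\{\rho\leq t\}$ are compact. We put $\delta=0$ and $\rho=\infty$ on $\partial\Omega$.

For $\alpha>-1$, let $A^2_\alpha$ be the space of holomorphic functions in $\Omega$ with
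\[
\|h\|_\alpha^2:=\int_\Omega|h|^2\delta^\alpha\,dV<\infty.
\]
It contains the constants, since $\partial\Omega$ is Lipschitz. By the Cauchy estimates, for each multi-index $\beta$ there are a constant $C$ and an integer $N$ such that
\begin{equation}\label{growth}
|\partial^\beta h(z)|\leq C\|h\|_\alpha\,\delta(z)^{-N},\qquad z\in\Omega.
\end{equation}

Let $f$ be holomorphic and $f=O(\delta^{-s})$, where $0\leq 2s<1+\alpha$. Multiplication by $f$ is then bounded from $A^2_{\alpha-2s}$ to $A^2_\alpha$. We define
\[
[f]:=\text{the closure of } fA^2_{\alpha-2s}\text{ in }A^2_\alpha,
\]
and call $f$ \textit{cyclic} if $[f]=A^2_\alpha$. Bounded functions correspond to $s=0$. This definition is suited to pseudoconvex domains, in which polynomials need not be dense. In convex domains, $[f]$ is the closure of the polynomial multiples of $f$, by the following standard fact.

\begin{lemma}
If $\Omega$ is convex and $\gamma>-1$, then the polynomials are dense in $A^2_\gamma$.
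\end{lemma}

\begin{proof}
Assume that $0\in\Omega$. Let $h\in A^2_\gamma$, $1/2<r<1$ and $t=1-r$. Since $\delta$ is concave and Lipschitz, $\delta(rz)\asymp\delta(z)+t$. A change of variables bounds the integral of $|h(rz)|^2\delta(z)^\gamma$ over $\{\delta\geq t\}$ by $C\|h\|_\gamma^2$. If $\delta(z)<t$, then $|h(rz)|^2$ is at most the mean of $|h|^2$ over a ball about $rz$, of radius comparable to $t$, on which $\delta\asymp t$. The integral of $\delta^\gamma$ over the part of $\{\delta<t\}$ lying in a ball of radius $Ct$ is $O(t^{2n+\gamma})$, so Fubini's theorem gives the same bound over $\{\delta<t\}$. Thus the dilations $h(rz)$ are bounded in $A^2_\gamma$, and converge weakly to $h$. Each of them is holomorphic near the compact convex set $\overline\Omega$, and is therefore a uniform limit of polynomials there.
\end{proof}

\subsection{The cut-off function}

A holomorphic map $\vp:\D\to\Omega$ has radial limits $\vp(\zeta)\in\overline\Omega$ at almost every $\zeta\in\T$.

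\begin{definition}
A holomorphic map $\vp:\D\to\Omega$ is a \textit{Beurling--Carleson disk} if
\[
\int_\T\rho\circ\vp\,dm<\infty.
\]
\end{definition}

This is condition \eqref{BCdisk}. Constant maps are allowed, and almost all boundary values of a Beurling--Carleson disk lie inside $\Omega$. We write $N^+$ for the Smirnov class of $\D$, which consists of the quotients of bounded analytic functions by bounded outer functions. The zero function is not regarded as outer.

\begin{lemma}\label{cutoff}
Let $\vp$ be a Beurling--Carleson disk, and define the outer function
\[
G(\lambda)=\exp\Big(-\int_\T\frac{\zeta+\lambda}{\zeta-\lambda}\,\rho(\vp(\zeta))\,dm(\zeta)\Big).
\]
Then $|G|\leq\delta\circ\vp$ in $\D$. With $N$ as in \eqref{growth}, the map $h\mapsto G^N\cdot(\partial^\beta h)\circ\vp$ is bounded from $A^2_\alpha$ to $H^\infty(\D)$. In particular, $(\partial^\beta h)\circ\vp\in N^+$ for all $h\in A^2_\alpha$ and all $\beta$.
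\end{lemma}

\begin{proof}
The function $\delta\circ\vp$ is bounded and superharmonic. With $P_\lambda$ denoting the Poisson kernel, we thus have
\begin{equation}\label{superh}
\delta(\vp(\lambda))\geq\int_\T P_\lambda\cdot(\delta\circ\vp)\,dm.
\end{equation}
The right-hand side is at least $|G(\lambda)|$ by Jensen's inequality. The remaining claims follow from \eqref{growth}.
\end{proof}

At $\lambda=0$ the lemma says that
\begin{equation}\label{rhomean}
\rho(\vp(0))\leq\int_\T\rho\circ\vp\,dm.
\end{equation}

\section{Permanence of inner factors along disks}\label{permsec}

If $\theta$ is an inner function and $p$ is a polynomial in one variable, then Lemma \ref{cutoff} shows that
\[
h\mapsto\int_\T (h\circ\vp)\,\overline\theta\,\zeta\,p\,G^N\,dm
\]
is a continuous functional on $A^2_\alpha$. These are the counterparts of the functionals used in \cite[Section 6]{LM}, and they all vanish on $h$ precisely when $\theta$ divides $h\circ\vp$. The resulting permanence principle takes the following form. Derivatives enter its proof because a disk may lie within the zero set of $f$.

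\begin{prop}\label{permanence}\textbf{(Permanence along a disk)}
Let $f\not\equiv0$ and $f=O(\delta^{-s})$, where $0\leq2s<1+\alpha$. If $g\in[f]$, then $q=g/f$ is holomorphic in $\Omega$, and $q\circ\vp\in N^+$ for every Beurling--Carleson disk $\vp$.
\end{prop}

\begin{proof}
Let $fh_k\to g$ in $A^2_\alpha$, with $h_k\in A^2_{\alpha-2s}$. About any point of $\Omega$ there are affine coordinates $(z',z_n)$ and a small polydisk such that $f$ has no zeros on $\{|z'|\leq r',\ |z_n|=r\}$. The functions $h_k$ converge uniformly on that set, and hence on the polydisk by the maximum principle. So $q$ is holomorphic.

Choose a multi-index $\beta$ of least order for which $F:=(\partial^\beta f)\circ\vp$ is not identically zero. One exists because $f$ does not vanish to infinite order at $\vp(0)$. By the Leibniz rule,
\begin{equation}\label{leibniz}
(\partial^\beta(fh))\circ\vp=F\cdot(h\circ\vp)
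\end{equation}
for every holomorphic $h$. Lemma \ref{cutoff} now gives
\[
G^NF\cdot(h_k\circ\vp)\to G^NF\cdot(q\circ\vp)\quad\text{in }H^\infty(\D).
\]
It also shows that $F$ and $h_k\circ\vp$ lie in $N^+$. If $\theta$ is the inner factor of $F$, then the functions on the left belong to the closed subspace $\theta H^\infty(\D)$, and so does their limit. Thus the product of $q\circ\vp$ with the outer function $G^NF/\theta$ is bounded, and $q\circ\vp\in N^+$.
\end{proof}

\section{Construction of Beurling--Carleson disks}\label{disksec}

\subsection{Modification of a closed disk}

By a \textit{closed disk} we mean a holomorphic map from a neighbourhood of $\cD$ into $\Omega$. We shall use the following result from \cite{poletsky} and \cite{BS}.

\begin{lemma}\textbf{(Poletsky's theorem)}
If $u:\Omega\to[0,\infty)$ is upper semicontinuous, then
\[
\widehat u(z):=\inf\Big\{\int_\T u\circ\vp\,dm:\ \vp\text{ a closed disk},\ \vp(0)=z\Big\}
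\]
is the largest psh minorant of $u$.
\end{lemma}

The next lemma is the usual Riemann--Hilbert step from the proof of that theorem. We give the argument because we need to keep track of Taylor coefficients.

\begin{lemma}\label{RH}
Let $u$ be as above, $\vp$ a closed disk, $\eta>0$ and $N\geq1$. There is a closed disk $\psi$ such that $\psi(\lambda)-\vp(\lambda)=O(\lambda^N)$ at the origin and
\[
\int_\T u\circ\psi\,dm<\int_\T\widehat u\circ\vp\,dm+\eta.
\]
\end{lemma}

\begin{proof}
Call the right-hand side $A$. Choose a continuous function $\tau>\widehat u\circ\vp$ on $\T$ with $\int\tau\,dm<A$. For each $\zeta\in\T$ there is a map $b$, holomorphic near $\cD$, such that
\[
b(0)=0,\qquad \vp(\zeta)+b(\cD)\subset\Omega,\qquad\int_\T u(\vp(\zeta)+b(\xi))\,dm(\xi)<\tau(\zeta).
\]
By upper semicontinuity, the same $b$ serves all nearby $\zeta$. So we can divide $\T$ into finitely many closed arcs $I_i$, each served by a single map $b_i$. Let $\chi:\T\to[0,1]$ be continuous and zero at the endpoints of the arcs, and put
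\[
B(\zeta,\xi)=b_i(\chi(\zeta)\xi),\qquad\zeta\in I_i,\ \xi\in\cD.
\]
This map is continuous, holomorphic in $\xi$, and zero for $\xi=0$. The points $\vp(\zeta)+B(\zeta,\xi)$ lie in a compact subset of $\Omega$ which does not depend on $\chi$, and $u$ is bounded there. If $\chi=1$ outside a set of small enough measure, then
\begin{equation}\label{double}
\int_\T\int_\T u(\vp(\zeta)+B(\zeta,\xi))\,dm(\xi)\,dm(\zeta)<A.
\end{equation}
Containment in a compact subset of $\Omega$ and inequality \eqref{double} both survive a small uniform perturbation of $B$. Passing to a Fej\'er mean in both variables, we may therefore assume that
\[
B(\zeta,\xi)=\sum_{k=-L}^L\sum_{l=1}^Lc_{kl}\zeta^k\xi^l,\qquad c_{kl}\in\C^n.
\]

For $a\in\cD$ set $\psi_a(\lambda)=\vp(\lambda)+B(\lambda,a\lambda^{N+L})$. The difference $\psi_a-\vp$ is a polynomial divisible by $\lambda^N$, and all the curves $\psi_a(\T)$ lie in one compact set $\{\rho\leq M\}$. The set of $a\in\cD$ for which $\psi_a(\cD)\subset\Omega$ is relatively open and contains $0$. It is also closed, since for such $a$ the maximum principle gives $\psi_a(\cD)\subset\{\rho\leq M\}$. Hence every $\psi_a$ is a closed disk. The mean of $\int u\circ\psi_a\,dm$ over $a\in\T$ equals the left-hand side of \eqref{double}, so some $\psi_a$ has the required properties.
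\end{proof}

\subsection{Passing to the boundary}

We need two facts from pluripotential theory, both of which can be found in \cite{klimek}. Let $P$ be the supremum of a family of psh functions which is locally bounded above, and let $P^*$ be its upper semicontinuous regularization. Then $P^*$ is psh, and by a theorem of Bedford and Taylor \cite{BT} the set $\{P<P^*\}$ is pluripolar. By Josefson's theorem, every pluripolar set is contained in $\{\ell=-\infty\}$ for some psh function $\ell\not\equiv-\infty$ on $\C^n$.

\begin{prop}\label{disks}\textbf{(Construction of Beurling--Carleson disks)}
Let $w:\Omega\to\mathbb{R}$ be continuous, with $w\geq\eps\rho$ for some $\eps>0$. Let $\F$ be the family of continuous psh functions $v\leq w$ which are bounded above, and let $P=\sup_{v\in\F}v$. For every $z_0\in\Omega$ and $\eta>0$ there is a Beurling--Carleson disk $\vp$ such that
\[
\vp(0)=z_0,\qquad\int_\T w\circ\vp\,dm\leq P^*(z_0)+\eta.
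\]
\end{prop}

\begin{proof}
The family $\F$ is closed under finite maxima, and it contains $-\eps\log(\delta+t)$ for every $t>0$. Hence $\eps\rho\leq P\leq P^*\leq w$. Put $K_j=\{\rho\leq j\}$ and
\[
w_j=\begin{cases}w&\text{on }K_j,\\ P^*&\text{on }\Omega\setminus K_j.\end{cases}
\]
These functions are upper semicontinuous, and $w_j\geq P^*$. We first show that
\begin{equation}\label{envelope}
\widehat{w_j}=P^*\quad\text{for every }j.
\end{equation}

Let $u\leq w_j$ be psh. Choose a psh function $\ell\not\equiv-\infty$ which equals $-\infty$ on $\{P<P^*\}$ and is at most $-1$ on $\Omega$. For $t>0$, the function $u_t=u+t\ell$ satisfies $u_t<w$ on $\Omega$ and $u_t<P$ on $\Omega\setminus K_j$. Each point of the compact set $\Sigma=\{\rho=j+1\}$ therefore has a neighbourhood on which $u_t$ is smaller than some member of $\F$. Taking a finite maximum, we find $v\in\F$ with $u_t<v$ on $\Sigma$.

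Near $K_{j+1}$, the standard regularizations of $u_t$ are smooth psh functions which decrease to $u_t$. By compactness one of them, say $\tilde u$, satisfies $\tilde u<w$ on $K_{j+1}$ and $\tilde u<v$ on $\Sigma$. Consider the function which equals $\max(\tilde u,v)$ on $K_{j+1}$ and $v$ elsewhere. It coincides with $v$ near $\Sigma$, so it belongs to $\F$. It follows that $u_t\leq P$ on $K_{j+1}$, and thus on all of $\Omega$. Letting $t\to0$ we get $u\leq P^*$ almost everywhere, and hence everywhere, both functions being psh. This proves \eqref{envelope}.

We now define closed disks $\vp_j$ and integers $N_j$, beginning with $\vp_0\equiv z_0$ and $N_0=0$. Given $\vp_{j-1}$, take $N_j>N_{j-1}$ so large that the part of the Taylor series of $\vp_{j-1}$ of degree at least $N_j$ has $H^2$-norm at most $2^{-j}$. By Lemma \ref{RH} and \eqref{envelope}, there is a closed disk $\vp_j$ with
\[
\vp_j(\lambda)-\vp_{j-1}(\lambda)=O(\lambda^{N_j}),\qquad
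\int_\T w_j\circ\vp_j\,dm<\int_\T P^*\circ\vp_{j-1}\,dm+2^{-j}\eta.
\]
Since $\eps\rho\leq P^*\leq w_j$ for all $j$, induction gives
\begin{equation}\label{budget}
\eps\int_\T\rho\circ\vp_j\,dm\leq\int_\T w_j\circ\vp_j\,dm\leq P^*(z_0)+\eta.
\end{equation}

The maps $\vp_j$ are uniformly bounded, and each Taylor coefficient is eventually constant in $j$. So they converge locally uniformly to a bounded holomorphic map $\vp$ with $\vp(0)=z_0$. By \eqref{budget}, the positive subharmonic functions $\rho\circ\vp_j$ are locally uniformly bounded in $\D$, and hence $\vp(\D)\subset\Omega$. The Taylor series of $\vp$ and $\vp_{j-1}$ agree below degree $N_j$, and the remaining parts of both series tend to zero in $H^2$. Consequently $\vp_j\to\vp$ in $H^2$, and along a subsequence almost everywhere on $\T$.

Fatou's lemma and \eqref{budget} now show that $\vp$ is a Beurling--Carleson disk. In particular, for almost every $\zeta$ we have $\vp(\zeta)\in\Omega$, and then $w_j(\vp_j(\zeta))\to w(\vp(\zeta))$ along the subsequence. A second application of Fatou's lemma gives the desired inequality.
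\end{proof}

\section{Cyclic vectors in Bergman spaces}\label{bergsec}

\subsection{Weighted approximation}

To return from psh functions to holomorphic ones, we use a special case of Berndtsson's form \cite{bern96} of the Donnelly--Fefferman estimate. For non-smooth weights see B\l ocki \cite{blocki04}, \cite{blocki05}. The only property of $\rho$ which it requires is that $-e^{-\rho}$ is psh.

\begin{lemma}\label{dbar}\textbf{(Donnelly--Fefferman--Berndtsson estimate)}
Let $0<r<1$, let $\phi$ be psh in $\Omega$, and let $a$ be a bounded function with compact support such that the form $a\,\db\rho$ is $\db$-closed. Then the equation $\db u=a\,\db\rho$ has a solution with
\[
\int_\Omega|u|^2e^{r\rho-\phi}\,dV\leq C_r\int_\Omega|a|^2e^{r\rho-\phi}\,dV,
\]
where $C_r$ depends only on $r$.
\end{lemma}

The second half of the next proof is a familiar way of approximating with respect to increasing weights; compare \cite{chen} and \cite{FW}.

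\begin{prop}\label{approx}
Let $w:\Omega\to\mathbb{R}$ be continuous, with $w\geq\eps\rho$ for some $\eps>0$. Assume that
\begin{equation}\label{submean}
w(\vp(0))\leq\int_\T w\circ\vp\,dm
\end{equation}
for every Beurling--Carleson disk $\vp$. If $\gamma>-1$, then $A^2_\gamma$ is dense in the space of holomorphic functions in $L^2(e^{-w}\delta^\gamma dV)$.
\end{prop}

\begin{proof}
Proposition \ref{disks} and \eqref{submean} give $P^*=w$, so that $P=w$ almost everywhere. The members of $\F$ are continuous, so $P$ is the supremum of countably many of them. Since $0\in\F$, we obtain bounded psh functions $0\leq v_1\leq v_2\leq\dots\leq w$ which converge to $w$ almost everywhere.

Let $q\in L^2(e^{-w}\delta^\gamma dV)$ be holomorphic. Fix a smooth function $\chi:\mathbb{R}\to[0,1]$ which equals $1$ on $(-\infty,0]$ and $0$ on $[1,\infty)$, and fix $r\in(0,1)$ with $r+\gamma>0$. For $T>0$ we have
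\[
\db\big(\chi(\rho-T)q\big)=\chi'(\rho-T)\,q\,\db\rho.
\]
Apply Lemma \ref{dbar} to this form, with $\phi=v_k+(r+\gamma)\rho$. We get a solution $u$ such that
\[
\int_\Omega|u|^2e^{-v_k}\delta^\gamma\,dV\leq C\int_{\{T\leq\rho\leq T+1\}}|q|^2e^{-v_k}\delta^\gamma\,dV,
\]
with $C$ independent of $k$ and $T$. The function $h=\chi(\rho-T)q-u$ is holomorphic. It belongs to $A^2_\gamma$ because $v_k$ is bounded. Since $v_k\leq w$,
\[
\int_\Omega|q-h|^2e^{-w}\delta^\gamma\,dV\leq2\int_{\{\rho\geq T\}}|q|^2e^{-w}\delta^\gamma\,dV+2C\int_{\{T\leq\rho\leq T+1\}}|q|^2e^{-v_k}\delta^\gamma\,dV.
\]
The last integral is over a compact set, so dominated convergence allows us to replace $v_k$ by $w$ in the limit $k\to\infty$. The resulting bound tends to zero as $T\to\infty$.
\end{proof}

\subsection{The cyclicity theorem}

\begin{thm}\label{main}\textbf{(Korenblum--Roberts theorem in several variables)}
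Let $\Omega\subset\C^n$ be a bounded domain which is convex, or pseudoconvex with $C^2$ boundary. Let $0\leq2s<1+\alpha$, and let $f\not\equiv0$ be holomorphic in $\Omega$ with $f=O(\delta^{-s})$.
\begin{enumerate}[(i)]
\item The function $f$ is cyclic in $A^2_\alpha$ if and only if $f\circ\vp$ is outer for every Beurling--Carleson disk $\vp$.
\item A holomorphic function $g=O(\delta^{-s})$ belongs to $[f]$ if and only if $g/f$ is holomorphic in $\Omega$ and $(g/f)\circ\vp\in N^+$ for every Beurling--Carleson disk $\vp$.
\end{enumerate}
\end{thm}

The conditions do not involve $\alpha$. Thus a bounded function which is cyclic in one of the spaces $A^2_\alpha$ is cyclic in all of them. Any two functions of polynomial growth are covered by taking $\alpha$ large.

\begin{proof}
The necessity in $(ii)$ is Proposition \ref{permanence}. If $f$ is cyclic, then that proposition with $g=1$ shows that $f$ has no zeros and that $1/(f\circ\vp)\in N^+$. Since also $f\circ\vp\in N^+$, this function is outer.

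For the sufficiency, fix $\eps>0$ so small that $\gamma:=\alpha-2s-\eps>-1$.

In $(i)$, the constant disks show that $f$ has no zeros. Normalize $f$ so that $|f|\leq\delta^{-s}$, and put
\[
w=(\eps+2s)\rho-2\log|f|.
\]
Then $w$ is continuous and $w\geq\eps\rho$. Condition \eqref{submean} follows from \eqref{rhomean} and the assumption that $f\circ\vp$ is outer. Moreover $e^{-w}\delta^\gamma=|f|^2\delta^\alpha$. For any $g\in A^2_\alpha$, Proposition \ref{approx} applied to $g/f$ gives functions $h_k\in A^2_\gamma\subset A^2_{\alpha-2s}$ with $\|g-fh_k\|_\alpha\to0$. So $f$ is cyclic.

In $(ii)$, let $q=g/f$ and
\[
w=\eps\rho+2\log^+|q|.
\]
Every $F\in N^+$ satisfies $\log^+|F(0)|\leq\int_\T\log^+|F|\,dm$, so \eqref{submean} holds again. Now
\[
e^{-w}\delta^\gamma=\frac{\delta^{\alpha-2s}}{\max(1,|q|^2)},
\]
which shows that $q\in L^2(e^{-w}\delta^\gamma dV)$. Since $|f|^2\max(1,|q|^2)=\max(|f|^2,|g|^2)\leq C\delta^{-2s}$, we also have $|f|^2\delta^\alpha\leq Ce^{-w}\delta^\gamma$. For $h\in A^2_\gamma$ it follows that
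\[
\|g-fh\|^2_\alpha\leq C\int_\Omega|q-h|^2e^{-w}\delta^\gamma\,dV,
\]
and by Proposition \ref{approx} the right-hand side can be made arbitrarily small.
\end{proof}

\section{Some uses of the criterion}\label{testsec}

\subsection{One variable}

Nothing above relied on the theorem of Korenblum and Roberts. We now recover it, and the proof shows how Beurling--Carleson disks give rise to Beurling--Carleson sets. For a finite positive singular measure $\mu$ on $\T$, write
\[
S_\mu(z)=\exp\Big(-\int_\T\frac{\xi+z}{\xi-z}\,d\mu(\xi)\Big).
\]

\begin{cor}\textbf{(Korenblum, Roberts)}
If $\mu$ vanishes on all Beurling--Carleson sets of measure zero, then $S_\mu$ is cyclic in the spaces $A^2_\alpha$ of $\D$.
\end{cor}

\begin{proof}
Let $\vp:\D\to\D$ be a Beurling--Carleson disk. The hypotheses on $\mu$ and $\vp$ are preserved by automorphisms of the target, so we may assume that $\vp(0)=0$. For $\xi\in\T$ put
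\[
h_\xi=\frac{\xi+\vp}{\xi-\vp},\qquad D(\xi)=1-\int_\T\Re h_\xi\,dm.
\]
By Fatou's lemma, $D$ is non-negative and upper semicontinuous. By Fubini's theorem,
\[
\int_\T\log|S_\mu\circ\vp|\,dm-\log|S_\mu(0)|=\int_\T D\,d\mu.
\]
To see that $S_\mu\circ\vp$ is outer, it is thus enough to verify \eqref{BCset} for each non-empty set $E=\{D\geq t\}$, $0<t<1$.

The function $\Re\arctan z$ is harmonic in the right half-plane and takes values in $(0,\pi/2)$. For $|z|<1$ it equals $\frac12\arctan\frac{2\Re z}{1-|z|^2}$, which is at most $\Re z/(1-|z|^2)$. For $\xi\in E$ and $x>0$, the mean value property of $\Re\arctan(xh_\xi)$ gives
\[
\arctan x\leq\frac{1-t}{1-t/2}\,x+\frac\pi2\,m\big(|xh_\xi|^2>t/2\big).
\]
The coefficient of $x$ is less than $1$, and $|h_\xi|\leq2/|\xi-\vp|$. Hence there are $c,r_0>0$, depending only on $t$, such that $m(|\vp-\xi|<r)\geq cr$ for $\xi\in E$ and $r<r_0$. Summing over a maximal $2r$-separated subset of $E$, we obtain
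\[
m\big(\dist(\cdot,E)<r\big)\leq C\,m\big(1-|\vp|<r\big),\qquad r<r_0.
\]
Integration against $dr/r$ now deduces \eqref{BCset} from \eqref{BCdisk}.
\end{proof}

\subsection{Two tests without disks}

The first test below allows $|f|$ to decay faster than every power of $\delta$, as the choice $\Lambda(t)=t\log(2+t)$ shows.

\begin{cor}
Let $f\not\equiv0$ be holomorphic in $\Omega$ with $|f|\leq1$. Each of the following conditions implies that $f$ is cyclic in all the spaces $A^2_\alpha$.
\begin{enumerate}[(i)]
\item We have $|f|\geq e^{-\Lambda(\rho)}$ for a positive non-decreasing function $\Lambda$ with $\int_1^\infty dt/\Lambda(t)=\infty$.
\item For some $\alpha>-1$, the intersection $\bigcap_{k\geq1}f^kA^2_\alpha$ contains a non-zero function.
\end{enumerate}
\end{cor}

\begin{proof}
Either condition implies that $f$ has no zeros. Let $\vp$ be a Beurling--Carleson disk, and let $\theta$ be the inner factor of $f\circ\vp$. We have to show that $\theta$ is constant.

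Assume $(i)$. The harmonic function $U=-\log|\theta|$ satisfies $0\leq U\leq\Lambda(\rho\circ\vp)$ and has radial limits zero almost everywhere. For $t>\rho(\vp(0))$, let $H$ be the harmonic measure in $\D$ of the set $\{\zeta\in\T:\rho(\vp(\zeta))>t-1\}$. At points of $\D$ where $\rho\circ\vp=t$, inequality \eqref{superh} gives $e^{-t}\geq e^{1-t}(1-H)$, and so $H>1/2$. The function which equals $(U-2\Lambda(t)H)^+$ on $\{\rho\circ\vp<t\}$ and zero elsewhere is therefore subharmonic in $\D$. It is bounded and dominated by $U$, so it vanishes identically. At the origin this says that
\[
\frac{U(0)}{\Lambda(t)}\leq2\,m(\rho\circ\vp>t-1).
\]
The right-hand side is integrable in $t$ at infinity, so $U(0)=0$.

Assume $(ii)$, and let $h\neq0$ lie in the intersection. Choose $\beta$ of least order with $F=(\partial^\beta h)\circ\vp\not\equiv0$. As in \eqref{leibniz}, we have $F/(f\circ\vp)^k=(\partial^\beta(h/f^k))\circ\vp$, which belongs to $N^+$. So every power of $\theta$ divides $F$, and $\theta$ is constant.
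\end{proof}

\subsection{Complex lines do not suffice}

\begin{prop}\label{example}
There is a bounded holomorphic function in the unit ball of $\C^2$ which is not cyclic in any $A^2_\alpha$, but whose restriction to the disk $L\cap\B$ is outer for every affine complex line $L$ meeting $\B$.
\end{prop}

\begin{proof}
Let
\[
Q(z)=\sqrt2\,z_1z_2^2\,(z_2+\sqrt2\,z_1^2)^2,\qquad\Phi(\lambda)=(\lambda,\lambda^2)/\sqrt2,
\]
so that $Q(\Phi(\lambda))=\lambda^9$. At a point of the sphere with $z_1z_2\neq0$, put $x=\sqrt2|z_1|$ and $y=\sqrt2|z_2|$. Since $x^2+y^2=2$, the number $t=y/x^2$ lies between $1$ and $y^2/x^2$. Hence
\[
|Q(z)|\leq(xy)^3\,\frac{2+t+t^{-1}}{4}\leq(xy)^3\,\frac{(x/y+y/x)^2}{4}=xy\leq1.
\]
Equality throughout requires $x=y=1$ and $z_2=\sqrt2z_1^2$. Thus $|Q|<1$ on $\overline\B\setminus\Phi(\T)$.

Let $\mu\neq0$ be a measure without atoms on a Beurling--Carleson set of measure zero, such as the middle-thirds Cantor set, and let $f=S_\mu\circ Q$. A line $L$ meets $\Phi(\T)$ in at most two points. Identify $L\cap\B$ with $\D$ by an affine map. The singular measure of $f|_L$ then consists of at most two atoms. The Schwarz--Pick lemma gives $1-|\lambda|\leq C(1-|Q|)$ on this disk, and $(1-|z|)\log|S_\mu(z)|\to0$ as $|z|\to1$ because $\mu$ has no atoms. So $(1-|\lambda|)\log|f|$ tends to zero at those two points, and $f|_L$ is outer.

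If $f$ were cyclic, then \eqref{growth} and the inequality $|\Phi(\lambda)|\leq|\lambda|$ would make $f(\Phi(\lambda))=S_\mu(\lambda^9)$ cyclic in some weighted Bergman space of $\D$. This is a singular inner function whose measure is carried by a Beurling--Carleson set of measure zero, so it is not cyclic, by \cite{shapiro} or \cite[Section 6]{LM}.
\end{proof}

\section{Cyclic vectors in Hardy spaces of the ball}\label{hardysec}

Let $\sigma$ be the normalized surface measure on the sphere $\Sp=\partial\B$, and let $H^p$ be the Hardy space of $\B$; see \cite{rudinball}. Cyclicity in $H^p$ means density of the polynomial multiples. We write $\mathcal{P}$ for the cone of functions which are continuous on $\overline\B$ and psh in $\B$.

\subsection{An extension estimate on the sphere}

We use the following theorem of Berndtsson \cite{bern06}: if $\Psi(t,z)$ is bounded and psh in $\D\times\B$, and $K_t$ is the Bergman kernel of $\B$ for the weight $e^{-\Psi(t,\cdot)}$, then $\log K_t(0,0)$ is subharmonic in $t$. The monotonicity argument below is that of Berndtsson and Lempert \cite{BL}, and the passage to a boundary norm is in the spirit of Guan's work \cite{guan}.

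\begin{lemma}\label{OT}
For each $\phi\in\mathcal{P}$ there is $g\in H^2$ with $g(0)=1$ and $\int_\Sp|g|^2e^{-\phi}\,d\sigma\leq e^{-\phi(0)}$.
\end{lemma}

\begin{proof}
Normalize $dV$ so that $\B$ has volume one, and for $t\in\cD$ let
\[
M(t)=\min\Big\{\int_\B|g(z)|^2e^{-\phi(tz)}\,dV(z):\ g\text{ holomorphic},\ g(0)=1\Big\}.
\]
This function is continuous and depends only on $|t|$. Since $M(t)=1/K_t(0,0)$ for $\Psi(t,z)=\phi(tz)$, the function $-\log M$ is subharmonic. Hence $M$ is non-increasing on $[0,1]$, and $M(0)=e^{-\phi(0)}$. Let $g$ be extremal for $t=1$. Rescaling gives $\int_{r\B}|g|^2e^{-\phi}dV\geq r^{2n}M(r)\geq r^{2n}M(1)$, and so
\[
\frac{1}{1-r^{2n}}\int_{\B\setminus r\B}|g|^2e^{-\phi}\,dV\leq M(1)\leq e^{-\phi(0)},\qquad0<r<1.
\]
As $\phi$ is bounded, this shows that $g\in H^2$. Now let $r\to1$.
\end{proof}

\subsection{The entropy criterion}

\begin{definition}
A probability measure $\nu$ on $\Sp$ is a \textit{Jensen measure} if $v(0)\leq\int v\,d\nu$ for all $v\in\mathcal{P}$. It has \textit{finite entropy} if $d\nu=W\,d\sigma$ with $\int W\log^+W\,d\sigma<\infty$.
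\end{definition}

\begin{thm}\label{hardy}\textbf{(Cyclicity in $H^p$ of the ball)}
Let $0<r\leq\infty$, $p>0$ and $1/p>1/2+1/r$. A function $f\in H^r$ is cyclic in $H^p$ if and only if $f(0)\neq0$ and
\begin{equation}\label{nuouter}
\log|f(0)|=\int_\Sp\log|f|\,d\nu
\end{equation}
for every Jensen measure $\nu$ of finite entropy. In particular, this describes the bounded cyclic vectors of $H^p$ for every $0<p<2$.
\end{thm}

For $n=1$ the only Jensen measure is $m$, and \eqref{nuouter} is Beurling's condition. For $n=2$ the measure $\sigma$ alone is not enough. Indeed, the function of Proposition \ref{example} satisfies \eqref{nuouter} for $\nu=\sigma$, by integration over slices, while $H^p$ embeds continuously in $A^2_\alpha$ for large $\alpha$. The proof of the theorem combines the standard duality between psh functions and Jensen measures \cite{gamelin} with the variational formula for entropy.

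\begin{proof}
Let $d\nu=W\,d\sigma$ have finite entropy. We first note that
\begin{equation}\label{usc}
\limsup_{k\to\infty}\int\log|h_k|\,d\nu\leq\int\log|h|\,d\nu<\infty\quad\text{if }h_k\to h\text{ in }H^p.
\end{equation}
Indeed, Young's inequality gives $pW\log^+|h_k|\leq1+|h_k|^p+W\log^+W$. So the positive parts $W\log^+|h_k|$ are uniformly integrable with respect to $\sigma$, and Fatou's lemma takes care of the negative parts.

Suppose that $p_kf\to1$ in $H^p$ for some polynomials $p_k$, and that $\nu$ is also a Jensen measure. Then $f(0)\neq0$. Every polynomial $h$ satisfies $\log|h(0)|\leq\int\log|h|\,d\nu$, by truncation from below, and \eqref{usc} extends this inequality to $f$. In the other direction,
\[
\log|p_k(0)|+\int\log|f|\,d\nu\leq\int\log|p_kf|\,d\nu.
\]
Here $p_k(0)\to1/f(0)$, and the upper limit of the right-hand side is at most $0$ by \eqref{usc}. This proves \eqref{nuouter}, for any $0<p<\infty$.

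For the converse, normalize $f(0)=1$. Define $t<r$ by $1/p=1/2+1/t$, and put $d\tau=|f|^t\,d\sigma$. We claim that
\begin{equation}\label{claim}
\inf\Big\{\int e^v\,d\tau:\ v\in\mathcal{P},\ v(0)=0\Big\}\leq1.
\end{equation}
Suppose instead that the infimum is $e^a$ with $a>0$. In the space of real continuous functions on $\Sp$, the open convex set $O=\{u:\int e^u\,d\tau<e^a\}$ is then disjoint from the convex cone formed by the restrictions of the competitors in \eqref{claim}. The Hahn--Banach theorem provides a real measure $\nu\neq0$ which is non-positive on $O$ and non-negative on the cone. Since $O$ is stable under subtraction of non-negative functions, $\nu$ is positive. After normalization it is a Jensen measure, and by adding constants to $u$ we get
\begin{equation}\label{DV}
\int u\,d\nu\leq\log\int e^u\,d\tau-a
\end{equation}
for all continuous $u$. Bounded approximation almost everywhere with respect to $\nu+\tau$ extends \eqref{DV} to all bounded Borel functions.

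Large multiples of indicator functions in \eqref{DV} show that $d\nu=k\,d\tau$ for some density $k$. The negative part of $\log k$ is $\nu$-integrable, because $k\log k\geq-1/e$. Apply \eqref{DV} to $\log k$ truncated at the levels $\pm M$, and let $M\to\infty$. This gives $\log k\in L^1(\nu)$ and
\[
\int\log k\,d\nu\leq-a.
\]
Next take $b>0$ with $t+b\leq r$. Applying \eqref{DV} to truncations of $b\log^+|f|$, we see that $\log^+|f|\in L^1(\nu)$. The density of $\nu$ with respect to $\sigma$ is $W=k|f|^t$, so $\nu$ has finite entropy. Now Jensen's inequality and \eqref{nuouter} yield
\[
0\leq\int W\log W\,d\sigma=\int\log k\,d\nu+t\int\log|f|\,d\nu\leq-a.
\]
This contradiction proves \eqref{claim}.

Let $v_j$ be a minimizing sequence in \eqref{claim}, and let $g_j\in H^2$ be given by Lemma \ref{OT} for $\phi=2v_j/t$. Multiplication by $f$ is bounded from $H^2$ to $H^p$, so $h_j=g_jf$ is a limit in $H^p$ of polynomial multiples of $f$. We have $h_j(0)=1$, and by H\"older's inequality
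\[
\|h_j\|_p\leq\|g_je^{-v_j/t}\|_2\,\|fe^{v_j/t}\|_t\leq1+o(1).
\]

It remains to check that $h_j\to1$ in $H^p$. Since $\int\log|h_j|\,d\sigma\geq0$, the integrals of the non-negative functions $|h_j|^p-1-p\log|h_j|$ tend to zero. As $e^x-1-x\geq c\min(|x|,x^2)$, it follows that $\log|h_j|\to0$ in $L^1(\sigma)$. After passing to a subsequence, the same holds in $L^1(\T)$ for almost every slice $\lambda\mapsto h_j(\lambda\zeta)$. On such a slice, the outer factors tend to $1$ at the origin, and also in measure on $\T$ by Kolmogorov's theorem on conjugate functions. The inner factors then tend to $1$ at the origin, and hence in $L^2(\T)$. So $h_j\to1$ in measure on $\Sp$. Together with the bound on the norms, this gives convergence in $H^p$, and $f$ is cyclic.
\end{proof}

\end{document}
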